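\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\gothm}{{\mathfrak m}}
\newcommand{\Art}{\operatorname{Art}}
\newcommand{\Kur}{\operatorname{Kur}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sst}{{\rm ss}}
\newcommand{\isom}{\cong}

\newtheoremstyle{citing}{}{}{\itshape}{}{\bfseries}{\textbf{.}}{.5em}{\thmnote{#3}}
\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Prop}[subsection]{Proposition}
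\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[subsection]{Definition}
\newtheorem{Ex}[subsection]{Example}
\theoremstyle{remark}
\newtheorem{Rem}[subsection]{Remark}
\theoremstyle{citing}
\newtheorem*{custom}{}
\numberwithin{equation}{section}

\title[Quotient singularities]{Quotient singularities and deformations of Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Bogomolov--Tian--Todorov theorem fails for Calabi--Yau orbifolds in every dimension $n\geq 3$, even if all singularities are hypersurface singularities. We then prove that every singularity defined by monomials occurs on the Kuranishi space of a Calabi--Yau orbifold. As an application, every such singularity is, up to smooth factors, the Kuranishi space of a Calabi--Yau variety with canonical singularities.
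\end{abstract}

\maketitle

\setlength{\parindent}{0em}
\setlength{\parskip}{0.3em}
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

In \cite{Ra93} Ran took up a question of Morrison: does the unobstructedness theorem of Bogomolov, Tian and Todorov extend to Calabi--Yau orbifolds? He proved that it does for orbifolds which are nonsingular in codimension two. The singularities of such an orbifold are rigid \cite{Sc71}, so all its deformations are locally trivial. Locally trivial deformations are in fact unobstructed for every Calabi--Yau orbifold, see \cite{GS21}.

We treat the remaining case, in which the singularities themselves can be deformed. The answer is negative. For $n\geq 3$ let
\[
\Sigma_n=\{(\ell,f) : \ell\cdot f=0\}\subset \C[u_1,\ldots,u_{n-2}]_1\times \C[u_1,\ldots,u_{n-2}]_{2n-1}
\]
be the scheme defined by the coefficients of the product $\ell\cdot f$.

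\begin{custom}[Theorem \ref{thm double}]
For every $n\geq 3$ there is a Calabi--Yau orbifold $X$ of dimension $n$, all of whose singularities have a local equation $w^2=\xi_1\xi_2$ or $w^2=\xi_1\xi_2\xi_3$, such that the Kuranishi space $\Kur(X)$ is smoothly equivalent to $(\Sigma_n,0)$. In particular $\Kur(X)$ is reducible, and it is non-reduced if $n\geq 4$.
\end{custom}

These are hypersurface singularities, so there is no local obstruction to deforming them. If we allow other quotient singularities and large dimensions, then the equations of the Kuranishi space can be prescribed to a large extent. This is our main result.

\begin{custom}[Theorem \ref{thm monomial}]
Let $t^{\alpha_1},\ldots,t^{\alpha_r}$ be non-constant monomials in $t_1,\ldots,t_k$. Then there are a Calabi--Yau orbifold $X$ with abelian quotient singularities and an integer $N$ such that
\[
\Kur(X)\isom \bigl(\{a_1t^{\alpha_1}=\ldots=a_rt^{\alpha_r}=0\},0\bigr)\times(\C^N,0),
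\]
where the first factor is a subspace of $\C^{k+r}$ with coordinates $t_1,\ldots,t_k,a_1,\ldots,a_r$.
\end{custom}

Thus components can have any multiplicity, and the first obstruction can appear at any order. Moving to a point where no $a_g$ vanishes, we obtain the following.

\begin{custom}[Corollary \ref{cor monomial}]
Every germ defined by monomials is smoothly equivalent to the Kuranishi space of a Calabi--Yau variety with canonical singularities, which may be taken to be a small deformation of an orbifold.
\end{custom}

Let us compare this with earlier work. Unobstructedness is known for Calabi--Yau varieties with isolated complete intersection Du Bois singularities by Friedman \cite{Fr25}, who builds on \cite{Na94} and \cite{Im25}. The first obstructed Calabi--Yau varieties with canonical singularities are due to Gross. In \cite{Gr94} he exhibits two components of the Kuranishi space, using that the number of anticanonical sections of a projective bundle over $\PP^1$ drops when the bundle is deformed. The general member of his family is not an orbifold. Theorem \ref{thm double} rests on the same mechanism. We apply it to the branch divisor of a double cover and determine the scheme structure. The examples in \cite{Gr97} come from isolated singularities which are themselves obstructed. Non-isolated quotient singularities can be obstructed as well, see \cite{BRS21}.

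The proof of Theorem \ref{thm monomial} passes through toric Fano varieties. Homogeneous deformations of complete toric varieties are studied in \cite{IV12}, and obstructed examples are given in \cite{IT20,IR24,Pe22}. The idea of asking which singularities occur on a deformation space up to smooth factors is Vakil's \cite{Va06}. We are not aware of an earlier statement of this kind for Kuranishi spaces of Calabi--Yau varieties.

The article is organized as follows. Section \ref{sec defo} collects the facts on deformation functors that we use. Theorem \ref{thm double} is proved in section \ref{sec double}. In section \ref{sec toric} we construct a toric Fano orbifold whose Kuranishi space has the equations $a_gt^{\alpha_g}=0$. Each variable smoothes a transversal $A_{m-1}$-singularity. The smoothing which belongs to $a_g$ is given by a function on the singular locus, and this function extends to the deformation with parameters $t$ only if $t^{\alpha_g}=0$. In section \ref{sec cy} we build a Calabi--Yau orbifold fibered over the Fano orbifold, which has the same Kuranishi space up to a smooth factor.

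\section*{Notations and conventions}

We work over $\C$. An \emph{orbifold} is a normal variety with quotient singularities. We always deform the variety, not the associated stack. A \emph{Calabi--Yau variety} is a normal projective variety $X$ with canonical singularities such that $\omega_X\isom\sO_X$ and $H^i(X,\sO_X)=0$ for $0<i<\dim X$. Recall that quotient singularities are rational and Cohen--Macaulay, and that they are canonical if they are Gorenstein.

Two germs of complex spaces $S$ and $S'$ are \emph{smoothly equivalent} if $S\times(\C^a,0)\isom S'\times(\C^b,0)$ for some $a,b$. For $\alpha,\beta\in\N^k$ we put $|\alpha|=\sum_i\alpha_i$, and $\beta\leq\alpha$ is understood componentwise.

%-------------------------------------------------------------
\section{Deformation functors}\label{sec defo}
%-------------------------------------------------------------

The material in this section is standard, and a general reference is \cite{Se06}. We write $\Art$ for the category of local Artin $\C$-algebras with residue field $\C$.

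\subsection{Hulls and Kuranishi spaces}\label{subsec hull}
For a variety $X$ let $D_X$ be the functor on $\Art$ of isomorphism classes of flat deformations of $X$. Its tangent space is $T^1_X$, and $T^2_X$ is an obstruction space. If $X$ is a complete intersection in a smooth variety $M$, with normal bundle $\sN$, then $T^i_X$ is the hypercohomology of the complex
\begin{equation}\label{tangent complex}
T_M\vert_X\longrightarrow\sN
\end{equation}
placed in degrees $0$ and $1$. The cokernel of this map is the sheaf $\sT^1_X$.

If $X$ is projective, the completed local ring of $\Kur(X)$ is the hull of $D_X$. Two germs with isomorphic completed local rings are isomorphic \cite{Ar68}, so it suffices to compute hulls. If $D'\to D$ is a smooth morphism of functors having hulls $R'$ and $R$, then $R'$ is a power series ring over $R$.

\subsection{Group actions}\label{subsec equivariant}
Let a torus $\TT$ act on a variety $U$, and let $G\subset\TT$ be a closed subgroup. We write $D^G_U$ for the functor of deformations together with a lifting of the $G$-action, where $G$ acts trivially on the base. The same notation is used for the action of a finite group. The tangent space of $D_U^G$ is $(T^1_U)^G$, and $(T^2_U)^G$ is an obstruction space. Suppose that $(T^1_U)^G$ is finite dimensional. As $\TT$ is linearly reductive, the hull can be constructed equivariantly, see \cite{Ri80}. This means the following.
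\begin{enumerate}
\item The hull is $R=P/I$, where $(P,\gothm)$ is the completed symmetric algebra on the dual of $(T^1_U)^G$ and $I\subset\gothm^2$ is a $\TT$-stable ideal.
\item The obstruction class embeds the dual of $I/\gothm I$ equivariantly into $T^2_U$.
\item Let $\TT/G$ act on $A\in\Art$. Then every $\TT$-equivariant deformation over $A$ is induced by an equivariant homomorphism $R\to A$.
\end{enumerate}

\begin{Lem}\label{lemma open}
Let $U$ be a Cohen--Macaulay variety and let $U^\circ\subset U$ be an open subset whose complement has codimension at least $3$. Then restriction $D_U\to D_{U^\circ}$ is an isomorphism. The same holds for $D_U^G\to D^G_{U^\circ}$ if $U^\circ$ is $G$-stable.
\end{Lem}
\begin{proof}
This is the argument of \cite{Sc71}. Let $\iota$ be the inclusion. By Lemma \ref{lemma depth} we have $\iota_*\sO_{U^\circ}=\sO_U$ and $R^1\iota_*\sO_{U^\circ}=0$. By induction on the length of $A$, the functor $\iota_*$ sends the structure sheaf of a deformation of $U^\circ$ over $A$ to that of a deformation of $U$, and it is inverse to restriction. This construction commutes with flat base change, so group actions extend.
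\end{proof}

\begin{Lem}\label{lemma torsor}
Let $G$ be a diagonalizable group and let $U\to V$ be a $G$-torsor. If $H^1(V,\sO_V)=H^2(V,\sO_V)=0$, then $D^G_U\isom D_V$.
\end{Lem}
\begin{proof}
An equivariant deformation of $U$ is a $G$-torsor over a deformation of $V$. The obstruction to lifting a torsor along a small extension of the base lies in $H^2(V,\sO_V)\otimes\operatorname{Lie}G$, and the liftings are classified by $H^1(V,\sO_V)\otimes\operatorname{Lie}G$.
\end{proof}

%-------------------------------------------------------------
\section{Double covers}\label{sec double}
%-------------------------------------------------------------

Fix $n\geq3$. We construct a double cover of a $\PP^{n-1}$-bundle over $\PP^1$ which is branched along a simple normal crossing divisor, and we compute all its deformations.

\subsection{The construction}\label{subsec double}
Let $B$ be the quotient of $(\C^2\setminus0)\times(\C^n\setminus0)$ by $(\C^*)^2$, where the coordinates $z_0,z_1$ and $u_1,\ldots,u_{n-2},y,x$ have the degrees
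\[
\deg z_i=(1,0),\quad \deg u_i=(0,1),\quad \deg y=(-1,1),\quad \deg x=(-2,1).
\]
This is a $\PP^{n-1}$-bundle over $\PP^1$, and $L:=\omega_B^{-1}=\sO(-1,n)$. The bundles $\sO(1,0)$ and $\sO(0,1)$ are globally generated. Let $g$ be a general section of $\sO(1,2n-2)$. By Bertini's theorem the section
\[
s_0=xyg\in H^0(B,L^2)
\]
defines a simple normal crossing divisor, with at most three branches at each point. Let $\pi:X\to B$ be the double cover given by $w^2=s_0$ in the total space of $L$.

The singularities of $X$ have local equations $w^2=\xi_1\cdots\xi_b$ with $b\in\{2,3\}$. The substitution $\xi_i=\eta_i^2$, $w=\eta_1\cdots\eta_b$ exhibits them as quotients of $\C^n$ by $(\Z/2)^{b-1}$. Moreover, $\omega_X=\pi^*(\omega_B\otimes L)$ is trivial and $\pi_*\sO_X=\sO_B\oplus\omega_B$. Hence $X$ is a Calabi--Yau orbifold.

\subsection{Deformations of the base}\label{subsec base}
By the Euler sequence, $H^1(B,T_B)$ is the sum of the groups $H^1(B,\sO(\deg v))$, where $v$ runs through the coordinates. Only $v=x$ contributes, and a basis is given by the \v{C}ech cocycles $u_i(z_0z_1)^{-1}\partial_x$ for the covering by $\{z_0\neq0\}$ and $\{z_1\neq0\}$.

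Let $A\in\Art$ and let $\ell\in\gothm_A\otimes\C[u]_1$ be a linear form. We glue the trivial deformations of the two charts by
\[
x\longmapsto x+\frac{\ell}{z_0z_1}
\]
and obtain a deformation $B_\ell$ of $B$. This family has a smooth base and a bijective Kodaira--Spencer map, so it is semi-universal. The gluing is homogeneous, so $L$ extends to a line bundle $L_\ell$ on $B_\ell$.

\begin{Def}
For $A\in\Art$ let $F(A)$ be the set of pairs $(\ell,s)$, where $\ell$ is as above and $s\in H^0(B_\ell,L_\ell^2)$ is a lifting of $s_0$. Sending $(\ell,s)$ to the double cover $w^2=s$ of $B_\ell$ defines a morphism $F\to D_X$.
\end{Def}

\begin{Lem}\label{lemma double smooth}
The morphism $F\to D_X$ is smooth.
\end{Lem}
\begin{proof}
Let $G=\Z/2$ be the covering group. The morphism factors as $F\to D_X^G\to D_X$, and we treat the two factors separately.

Take for $M$ in \eqref{tangent complex} the total space of $L$. Then $T_M\vert_X$ is an extension of $\pi^*T_B$ by $\pi^*L\cdot\partial_w$, and $\sN=\pi^*L^2$. After applying $\pi_*$, the anti-invariant part of $T_M\vert_X$ is an extension of $T_B\otimes L^{-1}$ by $L\cdot\partial_w$, and that of $\sN$ is $L\cdot w$. The differential sends $\partial_w$ to $2w$. So the anti-invariant part of $T^1_X$ is
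\[
H^1(B,T_B\otimes L^{-1})=H^1(B,\Omega_B^{n-1}),
\]
which vanishes because $B$ is toric and $n\geq3$. Thus $D_X^G\to D_X$ is bijective on tangent spaces and injective on obstruction spaces. Hence it is smooth.

Now let $A'\to A$ be a small extension. Let $X'$ be an equivariant deformation over $A'$ whose restriction to $A$ is given by $(\ell,s)$. The invariant part of $\sO_{X'}$ defines a deformation of $B$. By versality it is isomorphic to $B_{\ell'}$ for a lifting $\ell'$ of $\ell$, compatibly with the given isomorphism over $A$. The anti-invariant part is a line bundle on $B_{\ell'}$. As $H^1(B,\sO_B)=0$, its identification with $L_\ell^{-1}$ over $A$ extends to an identification with $L_{\ell'}^{-1}$. The multiplication of $\sO_{X'}$ is then given by a section $s'$ lifting $s$. So $F\to D_X^G$ is smooth.
\end{proof}

\begin{Lem}\label{lemma double equations}
The functor $F$ is prorepresented by a power series ring over $\widehat\sO_{\Sigma_n,0}$.
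\end{Lem}
\begin{proof}
We compute $H^0(B_\ell,L_\ell^2)$ by the \v{C}ech complex $C^0\to C^1$ of the two charts. Its terms are free $A$-modules spanned by Laurent monomials. The gluing preserves the exponent of $y$ as well as the difference of the exponents of $z_0$ and $z_1$. Hence the complex is a direct sum $C'\oplus C''$, where $C'$ is spanned by the monomials for which both numbers are zero.

The group $H^1(B,L^2)$ has as a basis the monomials $u^\beta(z_0z_1)^{-1}$ with $|\beta|=2n$, and these belong to $C'$. So the differential of $C''$ is surjective modulo $\gothm_A$, and therefore surjective. It follows that $H^0(C'')$ is free of finite rank and commutes with base change. This summand contributes a smooth factor to $F$.

Put $v=z_0z_1x$. On the overlap of the charts, the elements of $C'$ are the expressions $\Phi(u,v)/(z_0z_1)$, where $\Phi$ is a form of degree $2n$. Such an expression is regular on either chart if and only if $\Phi(u,0)=0$. The gluing is $v\mapsto v+\ell$. Therefore
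\[
H^0(C')=\{\Phi:\Phi(u,0)=\Phi(u,\ell)=0\}.
\]
As $s_0$ is divisible by $y$, its component in $C'$ is zero, so we have to take $\Phi$ with coefficients in $\gothm_A$. Write $\Phi=v\Psi$. Division with remainder gives a unique expression $\Psi=f(u)+(v-\ell)\Psi_1(u,v)$ with $\deg f=2n-1$. The form $\Psi_1$ is arbitrary, and the remaining condition is $\ell\cdot f=0$.
\end{proof}

\begin{Thm}\label{thm double}
For every $n\geq 3$ there is a Calabi--Yau orbifold $X$ of dimension $n$, all of whose singularities have a local equation $w^2=\xi_1\xi_2$ or $w^2=\xi_1\xi_2\xi_3$, such that $\Kur(X)$ is smoothly equivalent to $(\Sigma_n,0)$. In particular $\Kur(X)$ is reducible, and it is non-reduced if $n\geq 4$.
\end{Thm}
\begin{proof}
Take $X$ from \ref{subsec double} and combine Lemmas \ref{lemma double smooth} and \ref{lemma double equations} with \ref{subsec hull}. The last assertion is Lemma \ref{lemma sigma}.
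\end{proof}

%-------------------------------------------------------------
\section{Toric Fano orbifolds}\label{sec toric}
%-------------------------------------------------------------

Fix $k,r\geq1$ and nonzero vectors $\alpha_1,\ldots,\alpha_r\in\N^k$. We first write down a quasi-affine toric variety $U$ whose deformations in certain weights satisfy the equations $a_gt^{\alpha_g}=0$. We then divide a large open subset of $U$ by a group which retains only these weights.

\subsection{The variety $U$}\label{subsec U}
Let $J=\{1,\ldots,k+r\}$. We use variables $x_j,p_j,w_j$ for $j\in J$ and variables $q,q_{k+1},\ldots,q_{k+r}$, and we put $q_j:=q$ for $j\leq k$. For each $l\in\{0\}\cup J$ we add a block of $N_l$ auxiliary variables. All auxiliary variables together are denoted by $y$. Let
\[
Z=\Spec\C[x,p,w,q,y]/(w_j^m-x_jp_j:j\in J)
\]
and
\[
U=\{(p_j,q_j)\neq(0,0)\text{ for all }j\in J\}\subset Z.
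\]
The integers $N_l\geq2(k+r)+5$ and $m\geq3$ will be chosen in \ref{subsec grading}. Let $U^\circ\subset U$ be the open subset where at least two variables of each block are nonzero. Its complement in $U$ has codimension at least $4$.

The complete intersection $Z$ is a product of $A_{m-1}$-singularities and an affine space. In particular it is a toric variety, and we write $\TT$ for its torus. Every character of $\TT$ has a unique expression
\begin{equation}\label{character}
w^b\cdot\varphi,\qquad 0\leq b_j<m,
\end{equation}
where $\varphi$ is a Laurent monomial in $x,p,q,y$. The substitution $x_j=\xi_j^m$, $p_j=\eta_j^m$, $w_j=\xi_j\eta_j$ exhibits $Z$ as the quotient of an affine space $\widetilde Z$ by a finite diagonal group. Finally, we define the monomials
\[
\sigma_j=1\quad(j\leq k),\qquad \sigma_{k+g}=x^{\alpha_g}q^{|\alpha_g|-1}\quad(1\leq g\leq r),
\]
where $x^{\alpha_g}$ is a monomial in $x_1,\ldots,x_k$.

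\subsection{The grading}\label{subsec grading}
Let $e_0,e_1,\ldots,e_{k+r}$ be the standard basis of $\Q^{1+k+r}$ and let $\mathbf 1=\sum_le_l$. We call a vector \emph{positive} if all its coordinates are positive. Put
\[
\deg p_j=e_0-e_j,\qquad \deg q=\sum_{i\leq k}\deg p_i,\qquad \deg q_j=\deg p_j\quad(j>k),
\]
\[
\deg x_j=c_j\mathbf 1,\qquad \deg w_j=\tfrac1m(\deg x_j+\deg p_j),
\]
and give the variables of the $l$-th block the degree $\frac1me_l$. Here $c_j=3$ for $j\leq k$. For $j>k$ we take integers $c_j\geq3$ so large that
\begin{equation}\label{positive degree}
\deg(x_jp_jq_j/\sigma_j)\quad\text{is positive.}
\end{equation}
Note that \eqref{positive degree} holds for $j\leq k$ as well, and that $\deg w_j$ is positive for all $j$. The grading defines a subtorus $G_0\subset\TT$ with character group $\frac1m\Z^{1+k+r}$.

The sheaf $\omega_Z$ is generated by a residue form. This form is a $\TT$-eigenvector, and its weight $\kappa$ is the product of all the variables $q$, $w$ and $y$. Hence
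\[
\deg\kappa=\sum_{j\in J}\deg p_j+\frac1m\,\varepsilon,\qquad
\varepsilon=\sum_{j\in J}(\deg x_j+\deg p_j)+\sum_lN_le_l.
\]
The vector $\varepsilon$ is positive and does not depend on $m$. The degrees of the variables span finitely many linear hyperplanes, and these depend neither on $m$ nor on the $N_l$. We first choose the $N_l$ such that $\varepsilon$ lies on none of them. Then we choose $m$ so large that
\begin{enumerate}
\item[(a)] $\deg\kappa$ lies on none of these hyperplanes, and
\item[(b)] the $j$-th coordinate of $\deg\kappa$ is negative for every $j\in J$.
\end{enumerate}

Let $Z^\sst\subset Z$ be the set of $\kappa$-semistable points for $G_0$. Recall that a point is semistable if and only if $\deg\kappa$ lies in the cone spanned by the degrees of those variables which do not vanish there.

\begin{Lem}\label{lemma git}
We have $U^\circ\subset Z^\sst\subset U$. The group $G_0$ acts freely on $U^\circ$ and with finite stabilizers on $Z^\sst$. Every $G_0$-invariant function on $Z$ is constant.
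\end{Lem}
\begin{proof}
The only variables whose degree has a negative $j$-th coordinate are $p_j$ and $q_j$. So (b) gives $Z^\sst\subset U$.

At a point of $U$, either $q\neq0$ or $p_1\cdots p_k\neq0$, and for $j>k$ either $q_j\neq0$ or $p_j\neq0$. Hence $\sum_j\deg p_j$ is a sum of degrees of nonvanishing variables. At a point of $U^\circ$ all the vectors $\frac1me_l$ are such degrees, too. As $\varepsilon$ is positive, the point is semistable. As the $\frac1me_l$ generate the character group of $G_0$, its stabilizer is trivial.

At any semistable point the degrees of the nonvanishing variables span $\Q^{1+k+r}$ by (a), so the stabilizer is finite. Finally, the linear form with value $2$ on $e_0$ and value $1$ on the other $e_j$ is positive on the degrees of all variables. This gives the last assertion.
\end{proof}

\begin{Lem}\label{lemma fano}
Let $G\subset\TT$ be a closed subgroup with identity component $G_0$ which acts freely on $U^\circ$. Put $V=Z^\sst/G$ and $V^\circ=U^\circ/G$. Then the following holds.
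\begin{enumerate}
\item $V$ is a projective toric orbifold and $-K_V$ is ample.
\item $H^i(V^\circ,\omega_{V^\circ}^{\,b})=0$ for $i\in\{1,2\}$ and all $b\leq1$.
\item $D_V\isom D_{V^\circ}\isom D_U^G$.
\end{enumerate}
\end{Lem}
\begin{proof}
By Lemma \ref{lemma git}, the variety $V=\Proj\bigoplus_{b\geq0}\C[Z]_{\kappa^b}$ is a projective geometric quotient. Here the subscript denotes the weight for $G$. It is also the quotient of an open subset of $\widetilde Z$ by a diagonalizable group with finite stabilizers, so it has abelian quotient singularities. The action is free on $U^\circ$. Therefore $\sO_V(-bK_V)$ is the sheaf of functions of weight $\kappa^b$, and $-K_V$ is ample. This proves (1).

The sheaves $\sO_V(bK_V)$ are Cohen--Macaulay by \cite[Cor.~5.25]{KM98}, and $V\setminus V^\circ$ has codimension at least $4$. By Lemma \ref{lemma depth} we may therefore compute the groups in (2) on $V$. For $b\leq0$ they vanish by the Kawamata--Viehweg theorem \cite[Thm~2.70]{KM98}. For $b=1$ they vanish by Serre duality, because $\dim V>2$.

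Now Lemmas \ref{lemma open} and \ref{lemma torsor} give $D_V\isom D_{V^\circ}\isom D^G_{U^\circ}\isom D^G_U$.
\end{proof}

In particular, taking $G=G_0$, we see that $(T^1_U)^{G_0}$ is finite dimensional.

\subsection{The weights $\chi_j$}\label{subsec weights}
For each $j\in J$ we reserve two variables of the $0$-th block, using different variables for different $j$. By \eqref{positive degree} there is a monomial $\rho_j$ in the auxiliary variables such that
\[
\chi_j:=\frac{\sigma_j\rho_j}{x_jp_jq_j}
\]
has degree zero. We choose $\rho_j$ such that it contains the two variables reserved for $j$ with exponent one, and no other reserved variable. Let $\Lambda$ be the group of characters of $\TT$ generated by the $\chi_j$. The exponents of the reserved variables show that the $\chi_j$ are a basis of $\Lambda$, and that $\Lambda$ is a direct summand of the character group. Hence $H=\bigcap_j\ker\chi_j$ is a subtorus containing $G_0$, and $\Lambda$ is the group of characters which are trivial on $H$.

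\begin{Lem}\label{lemma weights}
Let $\chi\in\Lambda$.
\begin{enumerate}
\item The weight space $(T^1_U)_\chi$ is one-dimensional if $\chi=\chi_j$ for some $j\in J$, and zero otherwise.
\item The weight space $(T^2_U)_\chi$ is zero unless $\chi=\chi_{k+g}\prod_{i\leq k}\chi_i^{\alpha_{g,i}}$ for some $g$.
\end{enumerate}
\end{Lem}
\begin{proof}
The complex \eqref{tangent complex} is $\sT\to\sN$. Here $\sT$ is free on the $\partial_v$, where $v$ runs through the variables, and $\sN$ is free with one generator for each equation. We have equivariant exact sequences
\begin{equation}\label{long sequence}
H^{i-1}(\sT)\to H^{i-1}(\sN)\to T^i_U\to H^i(\sT)\to H^i(\sN)
\end{equation}
with
\[
H^i(\sT)_\chi=\bigoplus_vH^i(U,\sO_U)_{\chi v},\qquad H^i(\sN)_\chi=\bigoplus_{j\in J}H^i(U,\sO_U)_{\chi x_jp_j}.
\]
So we have to find out when $\chi\mu$ is a weight of $H^\bullet(U,\sO_U)$, where the multiplier $\mu$ is a variable or one of the products $x_jp_j$.

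Forgetting $w$ makes $U$ a finite free cover of the product of $\Omega_k\times\Omega_1^r$ with an affine space, in the notation of Lemma \ref{lemma omega}. By that lemma and the K\"unneth formula, a character \eqref{character} is a weight of $H^\bullet(U,\sO_U)$ if and only if the following three conditions hold.
\begin{enumerate}
\item[(i)] The exponents of all $x_j$ and of all auxiliary variables in $\varphi$ are nonnegative.
\item[(ii)] The exponent of $q$ is negative if and only if one of $p_1,\ldots,p_k$ has a negative exponent.
\item[(iii)] For $j>k$, the exponent of $q_j$ is negative if and only if that of $p_j$ is.
\end{enumerate}
In this case it occurs exactly once, and its cohomological degree is the number of variables among $q,q_{k+1},\ldots,q_{k+r}$ with negative exponent.

Write $\chi=\prod_{i\leq k}\chi_i^{\beta_i}\prod_g\chi_{k+g}^{\gamma_g}$, and suppose that $\chi\mu$ occurs. The multiplier contains at most one of the two variables reserved for a given index. So (i) forces $\beta\geq0$ and $\gamma\geq0$. The exponents in $\chi$ of the remaining relevant variables are
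\begin{align*}
x_{k+g},\,p_{k+g},\,q_{k+g}&:\ -\gamma_g, & p_i&:\ -\beta_i,\\
x_i&:\ \textstyle\sum_g\gamma_g\alpha_{g,i}-\beta_i, & q&:\ \textstyle\sum_g\gamma_g(|\alpha_g|-1)-|\beta|,
\end{align*}
where $i\leq k$. Note that $\mu$ contains at most one of the $x_j$, and only to the first power. We distinguish three cases.

Let $\gamma=0$ and $\beta=0$. Then $\chi\mu=\mu$ occurs in degree $0$. The map $H^0(\sT)_1\to H^0(\sN)_1$ is surjective, as one sees from the vector fields $w_j\partial_{w_j}$.

Let $\gamma=0$ and $\beta\neq0$. By (i), we have $\chi=\chi_i$ and $\mu\in\{x_i,x_ip_i\}$ for some $i\leq k$. The second multiplier violates (ii). The first one gives a class in $H^1(\sT)$.

Let $\gamma\neq0$. By (i), the vector $\gamma$ is the $g$-th unit vector for some $g$, we have $\mu\in\{x_{k+g},x_{k+g}p_{k+g}\}$, and $\beta\leq\alpha_g$. The second multiplier violates (iii). For the first one, the exponent of $q$ is $|\alpha_g|-1-|\beta|$, which is negative only if $\beta=\alpha_g$. So (ii) leaves two possibilities. For $\beta=0$ we get a class in $H^1(\sT)$, and for $\beta=\alpha_g$ we get a class in $H^2(\sT)$.

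In particular $H^\bullet(\sN)_\chi=0$ for $\chi\neq1$. Both claims now follow from \eqref{long sequence}.
\end{proof}

\subsection{Explicit deformations}\label{subsec explicit}
The class of weight $\chi_j$ can be written down. On the open subset $\{p_j\neq0\}$ of $U$ take the trivial deformation over $\C[\epsilon]/(\epsilon^2)$, and denote its coordinate by $x_j'$ instead of $x_j$. On $\{q_j\neq0\}$ replace the $j$-th equation by
\begin{equation}\label{first order}
w_j^m=x_jp_j+\epsilon\,\sigma_j\rho_j/q_j.
\end{equation}
Glue the two pieces by $x_j'=x_j+\epsilon\sigma_j\rho_j/(p_jq_j)$. This deformation has weight $\chi_j$. Its image in $H^0(U,\sT^1_U)$ is nonzero along $\{x_j=p_j=w_j=0\}$, so it spans $(T^1_U)_{\chi_j}$.

The first $k$ of these deformations can be carried out simultaneously and to all orders. Write
\[
U=W\times S_1\times\ldots\times S_r,
\]
where $S_g$ involves the four variables with index $k+g$, and $W$ involves all the others. Let $A$ be an Artinian quotient of $\C[t_1,\ldots,t_k]$ by a proper monomial ideal. The variety $W$ is covered by $\{q\neq0\}$ and $\{p_1\cdots p_k\neq0\}$. We define a deformation $W_A$ by the equations
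\[
w_i^m=x_ip_i+t_i\rho_i/q\qquad\text{respectively}\qquad w_i^m=x_i'p_i\qquad(i\leq k)
\]
on these two charts, glued by $x_i'=x_i+t_i\rho_i/(p_iq)$. It is $\TT$-equivariant if $t_i$ is given the weight $\chi_i^{-1}$. We put $U_A=W_A\times S_1\times\ldots\times S_r$.

The next lemma is the source of all obstructions.

\begin{Lem}\label{lemma function}
If the function $\sigma_{k+g}\rho_{k+g}$ on $W$ lifts to a regular function on $W_A$, then $t^{\alpha_g}=0$ in $A$.
\end{Lem}
\begin{proof}
Put $\alpha=\alpha_g$ and $\varphi=x^\alpha q^{|\alpha|-1}\rho_{k+g}$. Replacing a lifting $\Phi$ by one of its homogeneous components, we may assume that it has weight $\varphi$.

The coordinate ring of the chart $\{q\neq0\}$ is a free $A$-module. A basis consists of those expressions \eqref{character} in the variables of $W$ in which no variable other than $q$ has a negative exponent. Hence on this chart $\Phi$ is a linear combination of terms $t^\beta\cdot\varphi\prod_i\chi_i^{\beta_i}$, where the second factor has to be a basis element. The exponent of $p_i$ in this factor is $-\beta_i$. So only $\beta=0$ occurs, and $\Phi=\varphi$ on this chart.

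The other chart has the coordinate ring $A[w_i,p_i^{\pm1},q,y]$, and there
\[
\Phi=\rho_{k+g}\;q^{|\alpha|-1}\prod_{i\leq k}\Bigl(x_i'-\frac{t_i\rho_i}{p_iq}\Bigr)^{\alpha_i},\qquad x_i'=w_i^m/p_i.
\]
The coefficient of $q^{-1}$ is $\pm\, t^\alpha\rho_{k+g}\prod_i(\rho_i/p_i)^{\alpha_i}$. As $\Phi$ is regular, we conclude that $t^\alpha=0$.
\end{proof}

\subsection{The group $G$}\label{subsec G}
Consider the following characters of $\TT$: the weights of $(T^1_U)^{G_0}$ which do not lie in $\Lambda$, and the ratios $y'/y''$ of two different variables of the $0$-th block. They are finite in number, and none of them lies in $\Lambda$. Hence there is a one-parameter subgroup of $H$ on which all of them are nontrivial. Let $\Gamma$ be a subgroup of it of sufficiently large prime order, so that all these characters are injective on $\Gamma$. From now on we put
\[
G=G_0\cdot\Gamma\subset H,\qquad V=Z^\sst/G,\qquad V^\circ=U^\circ/G.
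\]
The group $G$ acts freely on $U^\circ$. Indeed, if $g_0\gamma$ fixes a point of $U^\circ$, then one of the ratios $y'/y''$ is trivial on $g_0\gamma$, and therefore on $\gamma$. So $\gamma=1$, and then $g_0=1$ by Lemma \ref{lemma git}. Thus Lemma \ref{lemma fano} applies to $G$.

\begin{Prop}\label{prop fano}
The hull of the deformation functor of the toric Fano orbifold $V$ is
\[
\C[[t_1,\ldots,t_k,a_1,\ldots,a_r]]/(a_1t^{\alpha_1},\ldots,a_rt^{\alpha_r}).
\]
\end{Prop}
\begin{proof}
By Lemma \ref{lemma fano} we have to compute the hull $R=P/I$ of $D^G_U$. By the choice of $\Gamma$, the space $(T^1_U)^G$ is the sum of the weight spaces with weights in $\Lambda$. So Lemma \ref{lemma weights} (1) gives $P=\C[[t,a]]$, where $t_i$ has weight $\chi_i^{-1}$ and $a_g$ has weight $\chi_{k+g}^{-1}$. These weights are independent, so every homogeneous element of $P$ is a scalar multiple of a monomial. By \ref{subsec equivariant} (2) and Lemma \ref{lemma weights} (2), the ideal $I$ is generated by some of the monomials $a_gt^{\alpha_g}$. It remains to show that all of them are needed.

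Suppose that $a_gt^{\alpha_g}\notin I$ for some $g$. Then $I$ is contained in the ideal generated by the $a_{g'}$ with $g'\neq g$. Let
\[
A=\C[t_1,\ldots,t_k]/\bigl(t_i^{\alpha_{g,i}+1}:i\leq k\bigr),
\]
so that $t^{\alpha_g}\neq0$ in $A$. The deformation $U_A$ from \ref{subsec explicit} is induced by an equivariant homomorphism $\psi:R\to A$. It sends $a_1,\ldots,a_r$ to zero, because their weights do not occur in $A$. By our assumption on $I$, the assignment
\[
t_i\mapsto\psi(t_i),\qquad a_g\mapsto\epsilon,\qquad a_{g'}\mapsto0\quad(g'\neq g)
\]
defines a homomorphism $R\to A[\epsilon]/(\epsilon^2)$. We obtain a first order deformation of $U_A$ over $A$, and hence a global section $\tau$ of the sheaf $\sT^1_{U_A/A}$. Modulo $\gothm_A$, this deformation is a nonzero class of weight $\chi_{k+g}$. After rescaling $\epsilon$, it is therefore the class \eqref{first order} for $j=k+g$.

Restrict $\tau$ to the open subset where $q_{k+g}\neq0$ and $p_{k+g'}\neq0$ for all $g'\neq g$. There $U_A$ is the product of $W_A$, the surface $\{w_{k+g}^m=x_{k+g}p_{k+g}\}$ and a smooth affine variety $S$. So $\sT^1_{U_A/A}$ has the direct summand
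\[
\sO_{W_A\times S}\otimes_\C\C[w_{k+g}]/(w_{k+g}^{m-1}).
\]
Take the component of $\tau$ in this summand and set $w_{k+g}=0$. The result is a regular function on $W_A\times S$, which up to sign lifts $\sigma_{k+g}\rho_{k+g}/q_{k+g}$ by \eqref{first order}. Evaluating at a point of $S$, we find a lifting of $\sigma_{k+g}\rho_{k+g}$ to $W_A$. This contradicts Lemma \ref{lemma function}.
\end{proof}

%-------------------------------------------------------------
\section[Calabi--Yau orbifolds with monomial equations]{Calabi--Yau orbifolds with monomial Kuranishi spaces}\label{sec cy}
%-------------------------------------------------------------

We keep the notation of section \ref{sec toric}. The orbifold $V$ need not be Gorenstein, so we cannot simply take an anticanonical divisor. Instead we use a pluri-anticanonical section to define a family of Fermat hypersurfaces over $V$.

\subsection{The construction}\label{subsec cy}
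Choose $d\geq5$ so divisible that the functions on $Z$ of $G$-weight $\kappa^d$ have no common zero on $Z^\sst$. Let $h$ be a general such function, and put
\[
\widehat X=\{h\,z_0^d+z_1^d+\ldots+z_{d-1}^d=0\}\subset Z^\sst\times(\C^d\setminus0).
\]
We let $G$ act on $z_0$ with weight $\kappa^{-1}$ and trivially on $z_1,\ldots,z_{d-1}$. A further factor $\C^*$ scales all the $z_i$. Then $G\times\C^*$ preserves $\widehat X$ and acts with finite stabilizers.

The $G$-invariant forms $z_1,\ldots,z_{d-1}$ and $h'z_0^d$, where $h'$ has weight $\kappa^d$, have no common zero. Hence the geometric quotient
\[
X=\widehat X/(G\times\C^*)
\]
exists and has a projective morphism $f:X\to V$. Put $X^\circ=f^{-1}(V^\circ)$. As $\widehat X\to Z^\sst$ is flat, the complement of $X^\circ$ in $X$ has codimension at least $4$. The variety $X^\circ$ is a hypersurface of degree $d$ in the projective bundle
\[
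\PP(\sE)=\Proj_{V^\circ}\Sym\sE,\qquad \sE=\omega_{V^\circ}^{-1}\oplus\sO_{V^\circ}^{\,d-1},
\]
and its equation is a section of $\Sym^d\sE$.

\begin{Lem}\label{lemma cy}
The variety $X$ is a Calabi--Yau orbifold with abelian quotient singularities.
\end{Lem}
\begin{proof}
Let $\widetilde Z^\sst$ be the preimage of $Z^\sst$ in the affine space $\widetilde Z$. By Bertini's theorem the zero scheme of $h$ on $\widetilde Z^\sst$ is smooth. Consider the preimage of $\widehat X$ in $\widetilde Z^\sst\times(\C^d\setminus0)$. At a singular point we would have $z_1=\ldots=z_{d-1}=0$, hence $z_0\neq0$, and both $h$ and its differential would vanish. So this preimage is smooth. The variety $X$ is its geometric quotient by a diagonalizable group with finite stabilizers. By Luna's slice theorem, $X$ has abelian quotient singularities.

The sheaf $\omega_{\widehat X}$ is generated by a residue form. Its weight for $G$ is $\kappa\cdot\kappa^{-1}$, and its weight for $\C^*$ is $d-d$, so it is invariant. The action is free over $X^\circ$. Hence $\omega_{X^\circ}$ is trivial, and so is $\omega_X$.

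On the fibers of $\widehat X/\C^*\to Z^\sst$, the structure sheaf has cohomology only in degrees $0$ and $d-2$. The top direct image is free on the class of $(z_0\cdots z_{d-1})^{-1}$, which has weight $\kappa$. Taking invariants we obtain
\begin{equation}\label{direct images}
f_*\sO_X=\sO_V,\qquad R^{d-2}f_*\sO_X\isom\omega_V,\qquad R^if_*\sO_X=0\quad\text{otherwise.}
\end{equation}
The cohomology of $\sO_V$ is concentrated in degree $0$, and that of $\omega_V$ in degree $\dim V$. By the Leray spectral sequence, $X$ is connected and $H^i(X,\sO_X)=0$ for $0<i<\dim X$.
\end{proof}

\begin{Prop}\label{prop smooth}
There is a smooth morphism $D_X\to D_V$.
\end{Prop}
\begin{proof}
By Lemma \ref{lemma open} we may replace $X$ and $V$ by $X^\circ$ and $V^\circ$. Let $X_A$ be a deformation of $X^\circ$ over $A\in\Art$. Since $f_*\sO_{X^\circ}=\sO_{V^\circ}$ and $R^1f_*\sO_{X^\circ}=0$, induction on the length of $A$ shows that $f_*\sO_{X_A}$ is the structure sheaf of a deformation $V_A$ of $V^\circ$. This defines the morphism. The induced map $f_A:X_A\to V_A$ is proper, and it is flat by the fiberwise criterion.

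We claim that $X_A$ is the zero scheme in $\PP(\sE_A)$ of a section of $\Sym^d\sE_A$, where
\[
\sE_A=\omega_{V_A/A}^{-1}\oplus\sO_{V_A}^{\,d-1}.
\]
All cohomology groups on $V^\circ$ which appear below vanish by Lemma \ref{lemma fano} (2). As $d\geq5$, it follows from \eqref{direct images} that $H^2(X^\circ,\sO)=H^2(V^\circ,\sO)=0$. So $\sO_{X^\circ}(1)$ lifts to a line bundle on $X_A$. Since $H^1(\sO(1))$ vanishes on the fibers of $f$, the direct image of this line bundle is a vector bundle on $V_A$ lifting $\sE$. The sheaf $\mathcal End(\sE)$ is a sum of copies of $\sO_{V^\circ}$ and $\omega_{V^\circ}^{\pm1}$, so it has no first cohomology. Hence this vector bundle is isomorphic to $\sE_A$ as a lifting of $\sE$.

We obtain a morphism $X_A\to\PP(\sE_A)$ extending the given embedding. It identifies $X_A$ with a relative Cartier divisor. The line bundle of this divisor lifts $\sO(d)$, and it is isomorphic to $\sO(d)$ because $H^1(\PP(\sE),\sO)=H^1(V^\circ,\sO)=0$. This proves the claim.

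Now let $A'\to A$ be a small extension and let $V_{A'}$ be a lifting of $V_A$. The bundle $\Sym^d\sE$ is a sum of line bundles $\omega_{V^\circ}^{-b}$ with $b\geq0$, so $H^1(V^\circ,\Sym^d\sE)=0$. Therefore the equation of $X_A$ lifts to a section of $\Sym^d\sE_{A'}$. The zero scheme of this section is a deformation over $A'$ which lifts $X_A$ and induces $V_{A'}$.
\end{proof}

\begin{Thm}\label{thm monomial}
Let $t^{\alpha_1},\ldots,t^{\alpha_r}$ be non-constant monomials in $t_1,\ldots,t_k$. Then there are a Calabi--Yau orbifold $X$ with abelian quotient singularities and an integer $N$ such that
\[
\Kur(X)\isom \bigl(\{a_1t^{\alpha_1}=\ldots=a_rt^{\alpha_r}=0\},0\bigr)\times(\C^N,0).
\]
\end{Thm}
\begin{proof}
The variety $X$ from \ref{subsec cy} is such an orbifold by Lemma \ref{lemma cy}. By Proposition \ref{prop smooth}, the hull of $D_X$ is a power series ring over the ring of Proposition \ref{prop fano}. We conclude by \ref{subsec hull}.
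\end{proof}

\begin{Cor}\label{cor monomial}
Every germ defined by monomials is smoothly equivalent to the Kuranishi space of a Calabi--Yau variety with canonical singularities, which may be taken to be a small deformation of an orbifold.
\end{Cor}
\begin{proof}
Let the germ be $Y=\{t^{\alpha_1}=\ldots=t^{\alpha_r}=0\}\subset(\C^k,0)$. After adding a new variable, together with the equation that it vanishes, we may assume $r\geq1$. Take $X$ as in Theorem \ref{thm monomial}. Choose a point of $\Kur(X)$ near the origin at which $t=0$ and $a_1\cdots a_r\neq0$, and let $X'$ be the fiber over it. The germ of $\Kur(X)$ at this point is $Y\times(\C^{r+N},0)$. By openness of versality \cite{Bi80}, this germ is smoothly equivalent to $\Kur(X')$.

It remains to see that $X'$ is a Calabi--Yau variety. As $H^2(X,\sO_X)=0$, an ample line bundle extends to the Kuranishi family, so $X'$ is projective. Its singularities are Gorenstein and, by \cite{El78}, rational. Hence they are canonical. The groups $H^i(X',\sO_{X'})$ vanish for $0<i<\dim X'$ by semicontinuity. Finally, as $H^1(X,\sO_X)=0$, a generator of $\omega_X$ extends to the nearby fibers.
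\end{proof}

\begin{Ex}
For the single monomial $t^b$ we obtain an orbifold whose Kuranishi space is $\{at^b=0\}$ times a smooth germ. All its first order deformations extend to order $b$, but not all of them extend to order $b+1$. One of the two components has multiplicity $b$, and the Kuranishi space of a general variety in this component is smoothly equivalent to $\Spec\C[t]/(t^b)$. With squarefree monomials, Corollary \ref{cor monomial} yields the Stanley--Reisner scheme of any simplicial complex.
\end{Ex}

\subsection{Outlook}
The varieties $X'$ in Corollary \ref{cor monomial} need not be orbifolds, and we do not know exactly which monomial ideals occur as Kuranishi spaces of orbifolds. The dimension of $X$ in Theorem \ref{thm monomial} grows with the monomials, and it would be interesting to know which germs occur in a fixed dimension. In all our examples several components of the singular locus meet. We do not know whether a Calabi--Yau orbifold can be obstructed if it has only transversal $A_1$-singularities along a smooth subvariety.

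\appendix

%-------------------------------------------------------------
\section{Commutative algebra}
%-------------------------------------------------------------

\begin{Lem}\label{lemma depth}
Let $Y$ be a variety, let $\mathcal F$ be a Cohen--Macaulay sheaf with support $Y$, and let $Y^\circ\subset Y$ be an open subset whose complement has codimension at least $c$. Then $H^i(Y,\mathcal F)\to H^i(Y^\circ,\mathcal F)$ is an isomorphism for $i\leq c-2$.
\end{Lem}
\begin{proof}
The depth of $\mathcal F$ along $Y\setminus Y^\circ$ is at least $c$. So the local cohomology with support in this set vanishes in degrees less than $c$.
\end{proof}

\begin{Lem}\label{lemma omega}
Let $\Omega_k=\{q\neq0\}\cup\{p_1\cdots p_k\neq0\}\subset\Spec\C[p_1,\ldots,p_k,q]$. Then $H^0(\Omega_k,\sO)=\C[p,q]$ and $H^i(\Omega_k,\sO)=0$ for $i\geq2$. A basis of $H^1(\Omega_k,\sO)$ is given by the Laurent monomials in which $q$ and at least one $p_i$ have negative exponent.
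\end{Lem}
\begin{proof}
The cohomology is computed by the \v{C}ech complex
\[
\C[p,q^{\pm1}]\oplus\C[p^{\pm1},q]\longrightarrow\C[p^{\pm1},q^{\pm1}].\qedhere
\]
\end{proof}

\begin{Lem}\label{lemma sigma}
The germ $(\Sigma_n,0)$ has two irreducible components. It is reduced if and only if $n=3$.
\end{Lem}
\begin{proof}
As $\C[u]$ is an integral domain, the underlying set is the union of the linear spaces $\{\ell=0\}$ and $\{f=0\}$. The ideal of this union is generated by all products of a coefficient of $\ell$ with a coefficient of $f$. These span the dual of $\C[u]_1\otimes\C[u]_{2n-1}$. The quadrics defining $\Sigma_n$ span the subspace dual to the quotient $\C[u]_{2n}$. The two spaces agree if and only if multiplication $\C[u]_1\otimes\C[u]_{2n-1}\to\C[u]_{2n}$ is injective, that is, if and only if there is a single variable $u_1$. As the ideals are homogeneous, they agree if and only if they agree at the origin.
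\end{proof}

\begin{thebibliography}{BRS21}

\bibitem[Ar68]{Ar68} M.~Artin, \emph{On the solutions of analytic equations}, Invent. Math. \textbf{5} (1968), 277--291.

\bibitem[Bi80]{Bi80} J.~Bingener, \emph{Offenheit der Versalit\"at in der analytischen Geometrie}, Math. Z. \textbf{173} (1980), 241--281.

\bibitem[BRS21]{BRS21} G.~Brown, M.~Reid and J.~Stevens, \emph{Tutorial on Tom and Jerry: the two smoothings of the anticanonical cone over $\PP(1,2,3)$}, EMS Surv. Math. Sci. \textbf{8} (2021).

\bibitem[El78]{El78} R.~Elkik, \emph{Singularit\'es rationnelles et d\'eformations}, Invent. Math. \textbf{47} (1978), 139--147.

\bibitem[Fr25]{Fr25} R.~Friedman, \emph{Unobstructed deformations for singular Calabi--Yau varieties}, arXiv:2506.09857.

\bibitem[GS21]{GS21} P.~Graf and M.~Schwald, \emph{The Kodaira problem for K\"ahler spaces with vanishing first Chern class}, Forum Math. Sigma \textbf{9} (2021).

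\bibitem[Gr94]{Gr94} M.~Gross, \emph{The deformation space of Calabi--Yau $n$-folds with canonical singularities can be obstructed}, arXiv:alg-geom/9402014.

\bibitem[Gr97]{Gr97} M.~Gross, \emph{Deforming Calabi--Yau threefolds}, Math. Ann. \textbf{308} (1997), 187--220.

\bibitem[IR24]{IR24} N.~Ilten and S.~Robins, \emph{Locally trivial deformations of toric varieties}, preprint, 2024.

\bibitem[IT20]{IT20} N.~Ilten and C.~Turo, \emph{Deformations of smooth complete toric varieties: obstructions and the cup product}, Algebra Number Theory \textbf{14} (2020).

\bibitem[IV12]{IV12} N.~Ilten and R.~Vollmert, \emph{Deformations of rational $T$-varieties}, J. Algebraic Geom. \textbf{21} (2012).

\bibitem[Im25]{Im25} Y.~Imagi, \emph{Deformations of compact Calabi--Yau conifolds}, arXiv:2504.03243.

\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Math. \textbf{134}, Cambridge University Press, 1998.

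\bibitem[Na94]{Na94} Y.~Namikawa, \emph{On deformations of Calabi--Yau $3$-folds with terminal singularities}, Topology \textbf{33} (1994), 429--446.

\bibitem[Pe22]{Pe22} A.~Petracci, \emph{On deformation spaces of toric singularities and on singularities of K-moduli of Fano varieties}, Trans. Amer. Math. Soc. \textbf{375} (2022).

\bibitem[Ra93]{Ra93} Z.~Ran, \emph{Unobstructedness of Calabi--Yau orbiKleinfolds}, arXiv:alg-geom/9308006.

\bibitem[Ri80]{Ri80} D.~S.~Rim, \emph{Equivariant $G$-structure on versal deformations}, Trans. Amer. Math. Soc. \textbf{257} (1980), 217--226.

\bibitem[Sc71]{Sc71} M.~Schlessinger, \emph{Rigidity of quotient singularities}, Invent. Math. \textbf{14} (1971), 17--26.

\bibitem[Se06]{Se06} E.~Sernesi, \emph{Deformations of algebraic schemes}, Grundlehren Math. Wiss. \textbf{334}, Springer, 2006.

\bibitem[Va06]{Va06} R.~Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. \textbf{164} (2006), 569--590.

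\end{thebibliography}

\end{document}
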